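\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\dH}{d_{\mathrm{H}}}
\newcommand{\dX}{d_{X}}
\newcommand{\fn}{\hat f_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lik}{\mathcal{L}}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Exact adaptive rates in multivariate log-concave density estimation}
\author{Claude}
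\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension $d$, the order of the risk of the log-concave maximum likelihood estimator when the true density has polyhedral support and a piecewise affine logarithm. In squared Hellinger, Kullback--Leibler and log-likelihood ratio loss alike, it is $n^{-1}\log^d n$ for $d\leq 3$, $n^{-1}\log^5 n$ for $d=4$, and $n^{-4/d}$ for $d\geq 5$. For each such density and all large $n$, our upper and lower bounds agree up to a factor depending only on $d$. When $d\leq 4$, the density enters only through the number of flags of its pieces. We also prove an oracle inequality with these rates, whose approximation term is an arbitrarily small multiple of the squared Hellinger distance. This improves the inequality of Feng, Guntuboyina, Kim and Samworth, which is confined to $d=2,3$ and has logarithmic exponents $9/2$ and $8$. As an application, the estimator attains the rate $n^{-4/7}$, up to logarithms, for all Lipschitz log-concave densities on $\R^3$.
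\end{abstract}

\section{Introduction}

An estimator defined by a shape constraint needs no tuning parameter, and yet it often becomes more accurate when the target is simple. Convex regression gives a good example. If a univariate convex regression function has $k$ affine pieces, then the least squares estimator has risk $O(kn^{-1}\log n)$, far below its worst-case risk \citep{Bellec}. For a lattice design in a $d$-dimensional polytope, \citet{KGGS} obtained the rates $k/n$ for $d\leq4$ and $(k/n)^{4/d}$ for $d\geq5$, and gave examples in which the second is attained. Their statements all hold up to powers of $\log n$.

Less is known about the corresponding problem in density estimation. Let $\mathcal F_d$ be the set of upper semi-continuous log-concave densities on $\R^d$. Given independent observations $X_1,\dots,X_n$ from $f_0\in\mathcal F_d$, with $n\geq d+1$, the likelihood almost surely has a unique maximiser $\fn$ over $\mathcal F_d$. Three loss functions are commonly used, and they are ordered:
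\begin{equation}\label{eq:losses}
\dH^2(\fn,f_0):=\int\bigl(\fn^{1/2}-f_0^{1/2}\bigr)^2\leq\KL(\fn,f_0)\leq\dX^2(\fn,f_0):=\frac1n\sum_{i=1}^n\log\frac{\fn(X_i)}{f_0(X_i)};
\end{equation}
see \citet[Section~1]{FGKS}. The worst-case squared Hellinger risk has order $n^{-4/5}$ for $d=1$ and, up to a logarithm, $n^{-2/(d+1)}$ for $d\geq2$ \citep{KS,KDR}. \citet{Samworth} gives a recent survey.

Faster rates are available when $\log f_0$ is piecewise affine. For $d=1$ and $k$ pieces, \citet{KGS} proved a bound of order $kn^{-1}\log^{5/4}n$. The strongest multivariate result of which we are aware is Theorem~2 of \citet{FGKS}. Write $\mathcal A_d$ for the set of $f\in\mathcal F_d$ with polyhedral support on which $\log f$ has finitely many affine pieces, and $\Gamma(f)$ for the total number of facets of these pieces. That theorem asserts that, for $d\in\{2,3\}$,
\begin{equation}\label{eq:FGKS}
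\E\,\dX^2(\fn,f_0)\leq\inf_{f\in\mathcal A_d}\Bigl\{\frac{C\,\Gamma(f)}{n}\log^{e_d}n+\KL(f_0,f)\Bigr\},\qquad e_2=\tfrac92,\quad e_3=8.
\end{equation}
For uniform densities on polytopes, the same paper reduces the exponents to $3$ and $6$. Its method, based on local bracketing entropy, does not extend to $d\geq4$, and it leaves the correct logarithmic factors open. In the other direction, $\fn$ vanishes outside the convex hull of the data, which gives a lower bound of order $n^{-1}\log^{d-1}n$ for a uniform density on a polytope \citep{BB}.

We show that the risk at every $f_0\in\mathcal A_d$ has exact order $R_d(n)/n$, where
\begin{equation}\label{eq:rate}
R_d(n):=\begin{cases}\log^dn&\text{if }d\leq3,\\ \log^5n&\text{if }d=4,\\ n^{1-4/d}&\text{if }d\geq5.\end{cases}
\end{equation}
Nearly parametric adaptation therefore persists in dimension four and fails from dimension five onwards, although the rate is always better than the worst-case one. Section~\ref{sec:oracle} contains an oracle inequality with these rates. Section~\ref{sec:exact} gives matching upper and lower bounds at each individual density, for all three losses in~\eqref{eq:losses}. Section~\ref{sec:lip} applies the oracle inequality to Lipschitz densities. The main results are proved in the Appendix, using auxiliary lemmas collected in Section~\ref{sec:tech}.

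\subsection{Notation and background}

We write $|A|$ for the volume of $A$, $\|x\|$ for the Euclidean norm (the operator norm for matrices), and $\B$ for the closed unit ball. Put $\log_+t:=1\vee\log t$. The positive constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on $d$ and on any parameters shown as subscripts. In the proofs, $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and may depend on all quantities held fixed, including $f_0$.

For non-negative functions $F,G$, let $H_A(F,G):=\int_A(F^{1/2}-G^{1/2})^2$. If $p:=\int_AF$ and $q:=\int_AG$ lie in $(0,\infty)$, then
\begin{equation}\label{eq:normalise}
p\,H_A(F/p,G/q)\leq2H_A(F,G).
\end{equation}
Indeed, if $\vartheta\in[0,\pi/2]$ is the angle between $F^{1/2}$ and $G^{1/2}$ in $L^2(A)$, then the left side is $2p(1-\cos\vartheta)$ and the right side is at least $2p\sin^2\vartheta$.

The estimator $\fn$ is affine equivariant and our losses are affine invariant. There is $a_d>0$ such that every isotropic $f\in\mathcal F_d$ (mean zero, identity covariance) satisfies
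\begin{equation}\label{eq:iso}
\Ind_{\{\|x\|\leq1/9\}}\lesssim f(x)\lesssim e^{-a_d\|x\|};
\end{equation}
see \citet[Theorem~5.14]{LV} and \citet[Theorem~2(a)]{KS}.

A \emph{polyhedron} will mean an intersection of finitely many closed half-spaces that has non-empty interior. By \citet[Proposition~1]{FGKS}, the support of $f\in\mathcal A_d$ has a unique subdivision into polyhedra $E_1,\dots,E_\kappa$ on which $\log f$ equals affine functions $\ell_1,\dots,\ell_\kappa$ with distinct gradients. We call the $E_j$ the \emph{cells} of $f$. Concavity gives $\log f=\min_j\ell_j$ on $\supp f$, and integrability implies that no cell contains a line. A \emph{flag} of a line-free polyhedron $E$ is a chain of faces $G_0\subset G_1\subset\dots\subset G_d=E$ with $\dim G_k=k$. We write $\fl(E)$ for the number of flags.

\section{Adaptation to piecewise log-affine densities in all dimensions}\label{sec:oracle}

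We measure the complexity of $f\in\mathcal A_d$ by
\[
\Phi(f):=\sum_{j=1}^\kappa\fl(E_j).
\]
We always have $\Gamma(f)\leq\Phi(f)$, and $\Phi(f)\leq12\,\Gamma(f)$ when $d\leq3$ (Lemma~\ref{lem:flags}). Thus $\Phi$ extends the parameter in~\eqref{eq:FGKS} to higher dimensions. Put $\sigma_d:=1\wedge(4/d)$.

\begin{theorem}\label{thm:oracle}
For every $d\geq1$ and $\eps>0$ there is $C_{d,\eps}$ such that, for all $f_0\in\mathcal F_d$ and $n\geq d+1$,
\[
\E\,\dX^2(\fn,f_0)\leq\inf_{f\in\mathcal A_d}\Bigl\{C_{d,\eps}\,\Phi(f)^{\sigma_d}\,\frac{R_d(n)}n+\eps\,\dH^2(f_0,f)\Bigr\}.
\]
\end{theorem}

Since $\dH^2\leq\KL$, taking $\eps=1$ gives~\eqref{eq:FGKS} with exponents $2$ and $3$ in place of $9/2$ and $8$. For $d=1$ it lowers the exponent $5/4$ of \citet{KGS} to $1$. The first term in the bound is a multiple of $\Phi(f)n^{-1}\log^5n$ when $d=4$, and of $\{\Phi(f)/n\}^{4/d}$ when $d\geq5$. Moreover, $\supp f$ need not contain $\supp f_0$. \citet{FGKS} imposed this condition in their Hellinger bound for a single cell (their Theorem~3), and expected that it could be removed.

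The proof bounds the log-likelihood ratio separately on small regions of each cell. These are versions of the Macbeath regions used in the cap coverings of \citet{ELR} and \citet{BL}; related dyadic decompositions appear in the entropy calculations of \citet{GW} and \citet{KGGS}. Consider a region that is expected to hold $N\geq 1$ observations. If $\fn/f$ is close to $1$ on a dilate of the region, then $\log(\fn/f)$ is concave and Lipschitz on the region itself, and its contribution is of order at most
\begin{equation}\label{eq:omega}
\omega_d(N):=\begin{cases}1&\text{if }d\leq3,\\ \log(eN)&\text{if }d=4,\\ N^{1-4/d}&\text{if }d\geq5.\end{cases}
\end{equation}
Otherwise a Hellinger term of order $N$ is available, and it absorbs the random fluctuation by a law of large numbers for convex sets. The large entropy of the class of convex sets, which is the obstacle to the earlier method, therefore has no effect on the rate. Summing $\omega_d$ over the regions gives~\eqref{eq:rate}.

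When $d=4$, an entropy integral would give $\log^2N$ in~\eqref{eq:omega}. We remove the extra logarithm by observing that passing to Moreau envelopes can only increase $L^2$ distances between convex functions (Lemma~\ref{lem:moreau}). This compares the class of convex Lipschitz functions with a Sobolev ellipsoid, to which generic chaining applies as in the treatment of optimal matching by \citet{Talagrand}.

\section{Adaptation at a fixed density: the exact order of the risk}\label{sec:exact}

Let $f\in\mathcal A_d$. For $x$ in the interior of a cell $E$ on which $\log f$ has gradient $\alpha$, define
\begin{equation}\label{eq:U}
U_x:=\{v\in\R^d:x\pm v\in E,\ |\alpha^\top v|\leq1\},\qquad\mu(x):=f(x)\,|U_x|.
\end{equation}
Thus $\mu(x)$ is, within a factor $e$, the mass of the largest symmetric neighbourhood of $x$ in $E$ on which $f$ stays within a factor $e$ of $f(x)$. Put
\[
\Theta(f):=\Phi(f)\quad\text{if }d\leq4,\qquad\qquad\Theta(f):=\int\mu^{-4/d}f\quad\text{if }d\geq5.
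\]
We use the same definitions for positive multiples of densities in $\mathcal A_d$.

\begin{theorem}\label{thm:exact}
For every $d\geq1$ there are $c_d,C_d>0$ with the following property. For each $f_0\in\mathcal A_d$ there is $n_0(f_0)$ such that, for all $n\geq n_0(f_0)$,
\[
c_d\,\Theta(f_0)\frac{R_d(n)}n\leq\E\,\dH^2(\fn,f_0)\leq\E\,\dX^2(\fn,f_0)\leq C_d\,\Theta(f_0)\frac{R_d(n)}n.
\]
\end{theorem}

For $d\leq4$, it follows that both the logarithmic factor and the complexity parameter in Theorem~\ref{thm:oracle} are optimal at every $f_0\in\mathcal A_d$. The number of flags plays a similar role for floating bodies and random convex hulls in polytopes \citep{Schutt,BB}. For $d\geq5$, if the cells of $f_0$ have masses $p_1,\dots,p_\kappa$, then
\[
\sum_jp_j^{1-4/d}\lesssim\Theta(f_0)\lesssim\Phi(f_0)^{4/d}.
\]
The first inequality holds because $\mu\leq ep_j$ on $E_j$, and the second follows from Lemma~\ref{lem:wet} and H\"older's inequality. The two sides have the same order if, for instance, $f_0(x)\propto\prod_{i=1}^de^{-h(x_i)}$ on $[0,1]^d$, where $h$ interpolates $t^2$ linearly between equally spaced knots. So the power $4/d$ of $\Phi$ in Theorem~\ref{thm:oracle} cannot be reduced either. We make no claim of optimality when $f_0$ varies with $n$; for very large $\Phi$ the worst-case bounds are better.

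For the lower bound we add a small, deterministic, strictly concave function to $\log f_0$. Its curvature leaves room for data-dependent bumps that raise the likelihood, as in the regression lower bound of \citet{KGGS}. When $d\leq4$, each flag supplies about $\log^dn$ nearly orthogonal perturbations of this type. When $d=4$, each of them gains a further logarithm from a multiscale construction modelled on that of \citet{AKT}. When $d\geq5$, the concave function is built from the universal barrier of \citet{NN}.

\section{Adaptation to Lipschitz densities}\label{sec:lip}

For $d=3$, \citet[Theorem~9]{FGKS} also studied classes $\mathcal F^{(\beta,\Lambda)}$, $\beta\geq1$, defined by a separation condition on contours, and proved the rate $n^{-\min\{(\beta+3)/(\beta+7),\,4/7\}}$ up to logarithms. By their Proposition~7, the isotropic members of these classes are $C\Lambda$-Lipschitz. The next result shows that the exponent $4/7$ holds for all $\beta\geq1$. This improves the polynomial rate whenever $\beta<7/3$.

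\begin{corollary}\label{cor:lip}
Let $\Lambda\geq1$, and let $f_0\in\mathcal F_3$ be an affine image of an isotropic density that is $\Lambda$-Lipschitz on $\R^3$. Then, for all $n\geq4$,
\[
\E\,\dX^2(\fn,f_0)\lesssim\Lambda^{3/7}n^{-4/7}\log^{27/7}n.
\]
\end{corollary}

\section{Appendix: Proofs}

Let $P$ be the law of $X_1$ and let $\nu_n:=\sum_{i=1}^n\delta_{X_i}-nP$. Without arguments, $\dX^2$ and $\dH^2$ refer to the pair $(\fn,f_0)$. We shall use the elementary bound
\begin{equation}\label{eq:fourth}
\E\,\nu_n(v)^4\lesssim(nPv^2)^2+nPv^4.
\end{equation}
Next, let $Q$ range over a grid of half-open cubes of side $\tau\leq1$. For convex $K$ and Borel $A$,
\begin{equation}\label{eq:grid}
|\nu_n(K\cap A)|\leq\sum_Q|\nu_n(Q\cap A)|+n\sum_{Q:\,Q\cap\partial K\neq\emptyset}P(Q\cap A),
\end{equation}
since $|\nu_n(A')|\leq|\nu_n(Q\cap A)|+nP(Q\cap A)$ for $A'\subseteq Q\cap A$. By convexity, $\partial K$ meets $\lesssim\tau^{1-d}$ of the cubes that intersect any given unit ball. Finally, define the local log-likelihood ratio
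\[
\Lik_A(F):=\sum_{i:X_i\in A}\log\frac{F(X_i)}{f_0(X_i)}-n\int_A(F-f_0),
\]
which is additive in $A$. Since $\log t\leq2(t^{1/2}-1)$, whenever $\log(F/f_0)$ is $P$-integrable on $A$ we have
\begin{equation}\label{eq:basic}
\Lik_A(F)\leq\nu_n\bigl(\Ind_A\log(F/f_0)\bigr)-nH_A(F,f_0).
\end{equation}

\subsection{Proofs of results in Section~\ref{sec:oracle}}

The following bound for one cell is the main step towards both theorems.

\begin{proposition}\label{prop:cell}
Let $f=e^\ell\Ind_E$, where $E$ is a polyhedron, $\ell$ is affine and $q:=\int f\leq1$. Put $m:=nq$ and $\mathcal N:=\{F\in\mathcal F_d:H_E(F,f)\leq q\log^{-3}m\}$. Suppose that $f_0\in\mathcal N$ and that $m$ exceeds a constant depending only on $d$. Then for every $\lambda>0$ there are an event $\Omega$ with $\Pr(\Omega^c)\lesssim m^{-4}$ and a random variable $Y\geq0$ with
\[
\E Y\leq C\lambda^{-1}\Theta(f)R_d(n)+C_\lambda\fl(E)\log^{d-1}n
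\]
such that, on $\Omega$, every $F\in\mathcal N$ satisfies
\begin{equation}\label{eq:cell}
\Lik_E(F)\leq-\frac n2H_E(F,f_0)+\lambda n\bigl\{H_E(F,f)+H_E(f_0,f)\bigr\}+Y.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove~\eqref{eq:cell} with $C\lambda$ in place of $\lambda$. For $F\in\mathcal N$, the functions $g:=\log(F/f)$ and $g_0:=\log(f_0/f)$ are concave on $E$.

\emph{Step 1: truncation.} Choose coordinates in which $f/q$ is isotropic. By~\eqref{eq:iso} and Lemma~\ref{lem:local} with $V=\B/27$, we have $|g|\lesssim\log^{-3/2}m$ on $\B/27$. Concavity then gives $g(x)\leq C(1+\|x\|)\log^{-3/2}m$ on $E$, and the same holds for $g_0$. Let
\[
A:=\{x\in\Int E:\|x\|\leq20a_d^{-1}\log m\}.
\]
For large $m$ we have $g,g_0\leq1$ on $A$, and $f_0(x)\lesssim qe^{-a_d\|x\|/2}$ on $E$. Hence $nP(E\setminus A)\lesssim m^{-4}$. Let $\Omega$ be the event that $E\setminus A$ contains no observation. On $\Omega$,
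\begin{equation}\label{eq:tail}
\Lik_{E\setminus A}(F)=-n\int_{E\setminus A}(F-f_0)\leq-nH_{E\setminus A}(F,f_0)+2nP(E\setminus A).
\end{equation}

\emph{Step 2: a covering.} Write $E=\bigcap_i\{y_i\geq0\}$ with $y_i$ affine. The condition $x\pm v\in E$ says that $|\nabla y_i^\top v|\leq y_i(x)$ for all $i$. Therefore
\begin{equation}\label{eq:doubling}
\tfrac12U_x\subseteq U_{x'}\subseteq\tfrac32U_x\qquad\text{whenever }x'\in x+\tfrac12U_x.
\end{equation}
Let $z$ range over a maximal subset of $\Int E$ for which the sets $z+U_z/30$ are disjoint; such a subset is countable. Put $V_z:=U_z/6$ and $B_z^*:=z+3V_z\subseteq \Int E$. For each $x\in\Int E$, the set $x+U_x/30$ meets some $z+U_z/30$. Then $U_x\subseteq3U_z$ by~\eqref{eq:doubling}, so $x\in z+V_z$. We may thus partition $A$ into Borel sets $B_z\subseteq z+V_z$. If $x\in B_z^*$, then $z+U_z/30$ lies in $x+2U_x$ and has volume $\gtrsim|U_x|$. So no point belongs to more than $C$ of the $B_z^*$.

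On $B_z^*$ we have $f\asymp f(z)$ and $\mu\asymp\mu(z)$, and $\int_{B_z^*}f\asymp\mu(z)$. Let $N_z:=n\mu(z)\leq em$. By bounded overlap and Lemma~\ref{lem:wet}, for each integer $t\geq0$ there are $\lesssim\fl(E)(1+t)^{d-1}$ points $z$ with $me^{-t}<N_z\leq me^{1-t}$. Hence
\begin{equation}\label{eq:sums}
\sum_z\bigl(N_z\wedge N_z^{-1}\bigr)\lesssim\fl(E)\log^{d-1}n,\qquad\sum_{z:N_z\geq1}\omega_d(N_z)\lesssim\Theta(f)R_d(n),
\end{equation}
where for $d\geq5$ the second bound follows instead from $\sum_z\mu(z)^{1-4/d}\lesssim\int\mu^{-4/d}f$.

By John's theorem, for each $z$ there are affine coordinates in which $d^{-1/2}\B\subseteq z+V_z\subseteq\B$ and $z$ is the origin. In these coordinates $nP$ has density $\lesssim N_z$ on $B_z$, because $g_0\leq1$ there. Put
\[
h_z:=n\{H_{B_z^*}(F,f)+H_{B_z^*}(f_0,f)\},\qquad\text{so that}\qquad\sum_zh_z\lesssim n\{H_E(F,f)+H_E(f_0,f)\}.
\]
Call $z$ \emph{regular} (for $F$) if $N_z\geq1$ and $h_z\leq c_0N_z$, where $c_0$ is a small constant depending on $d$.

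\emph{Step 3: regular regions.} For regular $z$, Lemma~\ref{lem:local} gives $|g|,|g_0|\lesssim\delta:=(h_z/N_z)^{1/2}$ on $z+2V_z$. In the coordinates just chosen, $g$ and $g_0$ are therefore $C\delta$-Lipschitz on $z+V_z$. Each agrees there with $-C\delta$ times a member of the class $\mathcal C$ in Lemma~\ref{lem:width}. Let $W_z:=\sup_{u\in\mathcal C}|\nu_n(u\Ind_{B_z})|$, which does not depend on $F$. By~\eqref{eq:basic},
\begin{equation}\label{eq:regular}
\Lik_{B_z}(F)+nH_{B_z}(F,f_0)\leq CW_z(h_z/N_z)^{1/2}\leq\lambda h_z+\frac{CW_z^2}{\lambda N_z}.
\end{equation}
Lemma~\ref{lem:width} gives $\E W_z^2\lesssim N_z\,\omega_d(N_z)$ whenever $N_z\geq1$.

\emph{Step 4: the other regions.} Fix $s\in(0,1/e)$ and let $\bar F:=F\vee sf$. Then
\[
\Lik_{B_z}(F)\leq\Lik_{B_z}(\bar F)+CsN_z,\qquad\frac n2H_{B_z}(F,f_0)\leq nH_{B_z}(\bar F,f_0)+CsN_z.
\]
On $B_z$ we have $\log(\bar F/f)=\log s+\int_{\log s}^1\Ind_{\{g>t\}}\,dt$, and the sets $\{g>t\}$ are convex. Apply~\eqref{eq:basic} to $\bar F$, and then~\eqref{eq:grid} with $\tau=s^2$ in the coordinates attached to $z$. This yields
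\[
\Lik_{B_z}(F)+\frac n2H_{B_z}(F,f_0)\leq Z_z+CsN_z,\quad\text{where}\quad Z_z:=3\log(1/s)\sum_Q|\nu_n(Q\cap B_z)|+|\nu_n(g_0\Ind_{B_z})|.
\]
Choose $s$ so that $(C+1)s\leq1\wedge c_0\lambda$. If $z$ is not regular, it follows that
\begin{equation}\label{eq:irregular}
\Lik_{B_z}(F)+\frac n2H_{B_z}(F,f_0)\leq\lambda h_z+Y_z,\qquad Y_z:=(Z_z-sN_z)^++N_z\Ind_{\{N_z<1\}}.
\end{equation}
Since $g_0\leq1$ on $B_z$, we have $|g_0|^kf_0\lesssim f$ there for $0\leq k\leq4$. Hence $\E Z_z\lesssim_\lambda N_z$, and by~\eqref{eq:fourth}, $\E Z_z^4\lesssim_\lambda N_z^2$ when $N_z\geq1$. Using $(Z_z-sN_z)^+\leq Z_z\wedge\{Z_z^4/(sN_z)^3\}$, we obtain $\E Y_z\lesssim_\lambda N_z\wedge N_z^{-1}$.

Adding~\eqref{eq:tail}, \eqref{eq:regular} and~\eqref{eq:irregular} proves~\eqref{eq:cell} with
\[
Y:=2nP(E\setminus A)+\sum_{z:N_z\geq1}\frac{CW_z^2}{\lambda N_z}+\sum_zY_z.
\]
This does not depend on $F$, and~\eqref{eq:sums} bounds its expectation.
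\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
We may assume that $\eps\leq1$, and it suffices to obtain the coefficient $2\eps$. Let $\rho:=1/(d+3)$, as in Lemma~\ref{lem:crude}.

Suppose first that $f$ has a single cell $E$, which contains $\supp f_0$, and put $\Delta^2:=\dH^2(f_0,f)$. We claim that
\begin{equation}\label{eq:onecell}
n\,\E\,\dX^2\leq C_\eps\bigl\{\fl(E)^{\sigma_d}R_d(n)+\fl(E)\log^{d-1}n\bigr\}+\eps n\Delta^2.
\end{equation}
Lemma~\ref{lem:crude} gives $\E\,\dX^2\lesssim n^{-\rho}$. This proves~\eqref{eq:onecell} if $n$ is bounded in terms of $d$ and $\eps$, and also for larger $n$ if $4\Delta^2>\log^{-3}n$. In the remaining case $f_0\in\mathcal N$, and by~\eqref{eq:losses}, $\fn\in\mathcal N$ whenever $4\dX^2\leq\log^{-3}n$. By Lemma~\ref{lem:crude} and Markov's inequality, this fails with probability $\lesssim n^{-4}$. Apply Proposition~\ref{prop:cell} with $\lambda=\eps/4$. As $\Lik_E(\fn)=n\dX^2$ and $H_E(\fn,f)\leq2H_E(\fn,f_0)+2\Delta^2$, we get $n\dX^2\leq\eps n\Delta^2+Y$ outside an event of probability $\lesssim n^{-4}$. That event contributes $\lesssim1$ to $n\,\E\,\dX^2$, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:crude}. Since $\Theta(f)\lesssim\fl(E)^{\sigma_d}$ by Lemma~\ref{lem:wet}, the claim follows.

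Now let $f\in\mathcal A_d$ be arbitrary and write $\Phi=\Phi(f)$. If $\Phi>n^{1-\rho}$, then $\Phi^{\sigma_d}R_d(n)/n\gtrsim n^{-\rho}$ and Lemma~\ref{lem:crude} suffices. So assume that $\Phi\leq n^{1-\rho}$. We split the sample as in \citet{KGS} and \citet{FGKS}, but treat the complement of $\supp f$ as well. Order the facet inequalities of $\supp f$ and classify exterior points by the first inequality that they violate. This extends the cells $E_1,\dots,E_\kappa$ to a covering of $\R^d$ by polyhedra $E_1,\dots,E_J$ with disjoint interiors, where $J\leq\kappa+\Gamma(f)\leq2\Phi$.

Let $p_j:=P(E_j)$, ignoring indices with $p_j=0$. Let $\hat p_j:=\int_{E_j}\fn$, and let $n_j$ be the number of observations in $E_j$. If $n_j>d$, let $D_j$ be the $\dX^2$ loss, relative to $f_0\Ind_{E_j}/p_j$, of the log-concave maximum likelihood estimator based on these observations. Since $\fn\Ind_{E_j}/\hat p_j\in\mathcal F_d$,
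\[
\sum_{i:X_i\in E_j}\log\frac{\fn(X_i)}{f_0(X_i)}\leq n_jD_j+n_j\log\frac{\hat p_j}{p_j}\leq n_jD_j+n(\hat p_j-p_j)+\frac{(n_j-np_j)^2}{np_j}.
\]
Here we applied $\log t\leq t-1$ to $n\hat p_j/n_j$ and to $n_j/(np_j)$. The last term has mean at most $1$. Also $\sum_{j:n_j>d}n(\hat p_j-p_j)\leq\sum_{j:n_j\leq d}np_j$, which has mean at most $(d+1)J$ because $\E(n_j+1)^{-1}\leq(np_j)^{-1}$. The sets with $n_j\leq d$ hold at most $dJ$ observations, whose expected contribution is $\lesssim J\log n$ by Lemma~\ref{lem:crude}. Thus
\[
n\,\E\,\dX^2\leq\sum_j\E\bigl(n_jD_j\Ind_{\{n_j>d\}}\bigr)+C\Phi\log n.
\]
Condition on the allocation of the observations to the $E_j$. For $j\leq\kappa$, use~\eqref{eq:onecell} and~\eqref{eq:normalise}. For $j>\kappa$, Lemma~\ref{lem:crude} bounds the conditional mean of $n_jD_j$ by $Cn_j^{1-\rho}\leq\eps n_j+C_\eps$, and $p_j=H_{E_j}(f_0,f)$. Altogether,
\[
n\,\E\,\dX^2\leq C_\eps\,\E\sum_{j\leq\kappa:\,n_j>d}\fl(E_j)^{\sigma_d}R_d(n_j)+C_\eps\Phi\log^dn+2\eps n\,\dH^2(f_0,f).
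\]
The sum is at most $\Phi^{\sigma_d}R_d(n)$, by monotonicity if $d\leq4$ and by H\"older's inequality if $d\geq5$. Finally, $\Phi\log^dn\lesssim\Phi^{\sigma_d}R_d(n)$ because $\Phi\leq n^{1-\rho}$.
\end{proof}

\subsection{Proofs of results in Section~\ref{sec:exact}}

Fix $f_0\in\mathcal A_d$, with cells $E_j$ and affine pieces $\ell_j$. A \emph{block} is a set $B=\zeta_B^{-1}([1,2]^d)$, where $\zeta_B$ is a specified invertible affine map. We write $N_B:=nP(B)$. Let $\mathcal V$ be the set of smooth functions $v$ with compact support in $(1,2)^d$ and $\|D^2v\|\leq1$ everywhere. Such functions satisfy $|v|\leq1$.

\begin{proposition}\label{prop:perturb}
Let $\eta=\eta_n\to0$. Suppose that for all large $n$ and each $j$ we are given a finite family $\mathcal B_j$ of blocks in $E_j$, weights $a_B>0$ and a function $b_j\colon\R^d\to\R$, all deterministic, such that:
\begin{enumerate}
\item[(a)] the blocks lie in a fixed bounded set, $\min_{B\in\mathcal B_j}\dist(B,\partial E_j)/\eta\to\infty$, and each block has $N_B\geq1$ and $\max_Bf_0\leq2\min_Bf_0$;
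\item[(b)] $\sum_{B\in\mathcal B_j}a_B\Ind_B(x)\leq b_j(x)\leq\eta(1+\|x\|)$ for all $x\in\R^d$;
\item[(c)] $b_j-\sum_{B\in\mathcal B_j}a_B\,v_B\circ\zeta_B$ is convex for every choice of $v_B\in\mathcal V$.
\end{enumerate}
Then, for each fixed $\theta\in(0,1]$ and all large $n$,
\begin{equation}\label{eq:perturb}
n\,\E\,\dX^2\geq c\,\theta\sum_j\sum_{B\in\mathcal B_j}a_B\{N_B\,\omega_d(N_B)\}^{1/2}-2\theta^2\,n\sum_j\int_{E_j}b_j^2f_0-O(n\eta^3).
\end{equation}
\end{proposition}

\begin{proof}
The hypotheses survive multiplication of all $a_B$ and $b_j$ by $\theta$, so we may take $\theta=1$. Let $v_B$ be the random function given by Lemma~\ref{lem:bumps} in the coordinates $\zeta_B$, and let $u_j:=\sum_{B\in\mathcal B_j}a_B\,v_B\circ\zeta_B$. On $\supp f_0$, define
\[
g:=\min_j(\ell_j-b_j+u_j)-\log f_0,\qquad b:=\log f_0-\min_j(\ell_j-b_j).
\]
Then $f_0e^g$ is log-concave by (c), and $b\geq0$ is deterministic. For $i\neq j$, the affine function $\ell_i-\ell_j$ is non-negative on $E_j$, so there it is at least $\|\nabla\ell_i-\nabla\ell_j\|\dist(\cdot,\partial E_j)$. By (a) and (b), for large $n$ both minima above are attained at the index $j$ on every block of $\mathcal B_j$. All the $u_j$ vanish off the blocks. Hence $g=-b+\sum_ju_j$ and $-2b\leq g\leq0$. Comparing $\fn$ with the density proportional to $f_0e^g$ gives
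\[
n\dX^2\geq\sum_{i=1}^ng(X_i)-n\log Pe^g\geq\nu_n(g)-nP(e^g-1-g)\geq\sum_j\nu_n(u_j)-\nu_n(b)-2nPb^2.
\]
The term $\nu_n(b)$ has mean zero, and Lemma~\ref{lem:bumps} bounds $\E\,\nu_n(u_j)$ from below.

On $E_j$ we have $b=\max_i\{b_i-(\ell_i-\ell_j)\}\leq\eta(1+\|x\|)$. Moreover $b=b_j$ there, except on the set $S$ where $|\ell_i-\ell_j|\leq\eta(1+\|x\|)$ for some $i\neq j$. For $r\geq1$, the set $S\cap r\B$ lies in finitely many slabs of width $O(\eta r)$, so it has volume $O(\eta r^d)$. Since $f_0$ decays exponentially, $Pb^2\leq\sum_j\int_{E_j}b_j^2f_0+O(\eta^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Write $\Theta=\Theta(f_0)$. Apply Proposition~\ref{prop:cell} to $f=f_0\Ind_{E_j}$ for each $j$, and add the results. By Lemma~\ref{lem:crude}, $\fn$ belongs to all the relevant sets $\mathcal N$ with probability $1-O(n^{-4})$, and the exceptional events are negligible as before. Since $\log^{d-1}n=o(R_d(n))$, for each fixed $\lambda\geq1/2$ we obtain
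\begin{equation}\label{eq:transfer}
n\,\E\,\dX^2\leq(\lambda-\tfrac12)\,n\,\E\,\dH^2+C\lambda^{-1}\Theta R_d(n)+o(R_d(n)).
\end{equation}
The choice $\lambda=1/2$ gives the upper bound. We shall prove that
\begin{equation}\label{eq:lower}
n\,\E\,\dX^2\gtrsim\Theta R_d(n)\qquad\text{for all large }n.
\end{equation}
The Hellinger lower bound then follows from~\eqref{eq:transfer} with $\lambda$ large in terms of $d$. For~\eqref{eq:lower}, it suffices to satisfy the hypotheses of Proposition~\ref{prop:perturb} with $n\eta^3=o(R_d(n))$ and, for every cell $E=E_j$ and all large $n$,
\begin{equation}\label{eq:goal}
\sum_{B\in\mathcal B_j}a_B\{N_B\,\omega_d(N_B)\}^{1/2}\gtrsim\Theta(f_0\Ind_E)R_d(n),\qquad n\int_Eb_j^2f_0\lesssim\Theta(f_0\Ind_E)R_d(n).
\end{equation}
We can then take $\theta$ in~\eqref{eq:perturb} small in terms of $d$.

\emph{The case $d\leq4$.} Consider a flag $G_0\subset\dots\subset G_d$ of $E$. Every proper face is the intersection of the facets containing it. So for $1\leq k\leq d$ there is an affine function $y_k$, non-negative on $E$, that vanishes on $G_{k-1}$ but not identically on $G_k$. Pick $w_k$ in the relative interior of $G_k$ for $0\leq k\leq d$. Then $y_k(w_l)=0$ for $l<k$, and $y_k(w_k)>0$. Thus $y_1,\dots,y_d$ are affine coordinates with origin $w_0$, and $\aff G_k=\{y_{k+1}=\dots=y_d=0\}$.

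Let $L:=\lfloor(\log_2n)/200\rfloor$. For each integer vector $i$ with $(2k-1)L<i_k\leq2kL$ for all $k$, put $s_k:=2^{-i_k}$ and define a block by
\[
\zeta_B:=(y_1/s_1,\dots,y_d/s_d).
\]
Let $\mathcal B_j$ consist of these $\fl(E)L^d$ blocks, over all flags and all $i$. We have
\[
s_1\leq2^{-L},\qquad s_{k+1}\leq2^{-L}s_k,\qquad s_d\geq n^{-1/25},\qquad s_1\cdots s_d\geq n^{-1/10}.
\]
For $k\geq1$, the $k$th barycentric coordinate relative to $w_0,\dots,w_d$ is $y_k/y_k(w_k)$ plus a linear combination of $y_{k+1},\dots,y_d$. For large $n$, these coordinates are positive and small on $\zeta_B^{-1}([1/2,3]^d)$, so this set lies in $E$. Hence $1/\dist(B,\partial E)=O(n^{1/25})$ and $1/N_B=O(n^{-9/10})$. The blocks shrink to vertices of $E$, so (a) holds with $\eta:=n^{-2/5}$. Also $n\eta^3\to0$.

Define the convex Lipschitz function
\[
\Psi(z):=2(1+4d)^{3/2}\Bigl\{2d+\tfrac12(1+\|z\|^2)^{1/2}-\sum_{k=1}^dz_k\Bigr\}^+.
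\]
On $[1,2]^d$ it satisfies $\Psi\geq1$ and $D^2\Psi\succeq I$. On $[0,\infty)^d$ it is bounded by $C$ and vanishes outside $[0,4d+1]^d$. Put
\[
a_B:=\{\omega_d(n)/N_B\}^{1/2},\qquad b_j:=\sum_{B\in\mathcal B_j}a_B\,\Psi\circ\zeta_B.
\]
Condition (c) holds term by term. Condition (b) holds because $b_j(x)=O(n^{-0.41}\log^5n)(1+\|x\|)$. As $\omega_d(N_B)\asymp\omega_d(n)$ and $\omega_d(n)L^d\asymp R_d(n)$ for large $n$, the first bound in~\eqref{eq:goal} follows.

For the second, let $K_B:=\zeta_B^{-1}([0,4d+1]^d)$. Since $\zeta_B(E)\subseteq[0,\infty)^d$, we have $\Psi\circ\zeta_B\lesssim\Ind_{K_B}$ on $E$. The boxes $K_B$ shrink to vertices of $E$, so for large $n$,
\[
n\int_Eb_j^2f_0\lesssim\omega_d(n)\sum_{B,B'\in\mathcal B_j}r(B,B'),\qquad r(B,B'):=\frac{|K_B\cap K_{B'}|}{(|K_B|\,|K_{B'}|)^{1/2}}.
\]
If $B$ and $B'$ come from the same flag, then $r(B,B')=\prod_k2^{-|i_k-i_k'|/2}$, and such pairs contribute $\lesssim\fl(E)L^d$ to the sum. If their flags start at different vertices, then $r(B,B')=0$ for large $n$. Otherwise the flags share a vertex and $G_k\neq G_k'$ for some $1\leq k<d$. By symmetry assume that $s_{k+1}'\leq s_{k+1}$. As $\aff G_k\neq\aff G_k'$, some $y_l'$ with $l>k$, written as a linear combination of $y_1,\dots,y_d$, has a non-zero coefficient on some $y_h$ with $h\leq k$. On $K_{B'}$ we have $|y_l'|\lesssim s_{k+1}\leq2^{-L}s_h$. Integrating first over $y_h$ gives $|K_B\cap K_{B'}|=O(2^{-L})|K_B|$, and hence $r(B,B')=O(2^{-L/2})$. These pairs contribute $O(L^{2d}2^{-L/2})=o(1)$. This proves~\eqref{eq:goal}.

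\emph{The case $d\geq5$.} Let $\Theta_E:=\int_E\mu^{-4/d}f_0$, which is finite by Lemma~\ref{lem:wet}. Choose a finite union of closed cubes $K\subseteq\Int E$ carrying at least half of this integral. Let $\beta$ be the function in Lemma~\ref{lem:barrier}. For large $M$, the function $x\mapsto\inf_{y\in\Int E}\{\beta(y)+M\|x-y\|\}$ is non-negative, convex and Lipschitz on $\R^d$, is at most $\beta$ on $\Int E$, and equals $\beta$ near $K$. Convolve it with a smooth probability kernel of sufficiently small support. The singular part of the Hessian of a convex function is positive semi-definite, and $\det^{1/d}$ is monotone and concave on positive semi-definite matrices. So the resulting smooth, convex, Lipschitz function $\tilde\beta\geq0$ satisfies
\[
\int_E\tilde\beta^2f_0\lesssim\Theta_E,\qquad\text{and on $K$,}\qquad\tilde\beta>0,\quad(\det D^2\tilde\beta)^{1/d}\gtrsim f_0^{2/d}\mu^{-4/d}.
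\]
Divide $K$ into boxes so small that $f_0$, $\mu$ and the quadratic form $D^2\tilde\beta$ each vary by a factor of at most $2$ on every box. Fill at least half of each box with finitely many disjoint blocks that are cubes for the inner product given by $D^2\tilde\beta$ at its centre. Call this family $\mathcal B_j$; it does not depend on $n$. For $B\in\mathcal B_j$ we have $D^2(\tilde\beta\circ\zeta_B^{-1})\succeq t_BI$ on $[1,2]^d$, where $t_B\asymp|B|^{2/d}(\det D^2\tilde\beta)^{1/d}$ on $B$. If the blocks are small enough, then also $t_B\leq\tilde\beta$ on $B$.

Put $a_B:=n^{-2/d}t_B$ and $b_j:=n^{-2/d}\tilde\beta$. Conditions (a)--(c) hold with $\eta=O(n^{-2/d})$, and $n\eta^3=o(R_d(n))$. Finally, $n\int_Eb_j^2f_0\lesssim\Theta_En^{1-4/d}$ and
\[
\sum_Ba_BN_B^{1-2/d}=n^{1-4/d}\sum_Bt_BP(B)^{1-2/d}\gtrsim n^{1-4/d}\int_K\mu^{-4/d}f_0\gtrsim\Theta_E\,n^{1-4/d}.
\]
This is~\eqref{eq:goal}.
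\end{proof}

\subsection{Proof of the result in Section~\ref{sec:lip}}

We use Theorem~1.1 of \citet{AAFM}: for all $\eta$ below a universal constant, every convex body of unit diameter in $\R^4$ is within Hausdorff distance $\eta$ of a polytope having $\lesssim\eta^{-3/2}$ faces of all dimensions.

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
We may assume that $f_0$ is isotropic. By Lemma~\ref{lem:crude}, we may also assume that $n$ is large and $\Lambda\leq n$. Let $\eta:=(\Lambda n)^{-2/7}\log^{3/7}n\in[1/n,1/2]$ and
\[
K:=\{(x,t)\in\R^4:-\log n-2\leq t\leq\log f_0(x)\}.
\]
By~\eqref{eq:iso}, this convex body has diameter $\asymp\log n$. Take a polytope $\Pi$ within Hausdorff distance $\eta$ of $K$ with $\lesssim(\eta^{-1}\log n)^{3/2}$ faces. Then
\[
K^-:=\{z:z+\eta\B\subseteq K\}\subseteq\Pi\subseteq K^+:=K+\eta\B,\qquad|K^+\setminus K^-|\lesssim\eta\log^3n.
\]
Let $f(x):=\sup\{e^t:(x,t)\in\Pi\}$, with $\sup\emptyset:=0$. The cells of $f$ are the projections of the upper facets of $\Pi$, and each $2$-face of $\Pi$ lies in two facets. So $\Phi(f)\leq12\,\Gamma(f)\lesssim(\eta^{-1}\log n)^{3/2}$.

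The inclusion $\Pi\subseteq K^+$ gives $f\leq e^\eta(f_0+\Lambda\eta)$. The inclusion $K^-\subseteq\Pi$ gives $f\geq e^{-\eta}(f_0-\Lambda\eta)$ wherever $f_0-\Lambda\eta\geq1/n$. Hence $|f-f_0|\lesssim\Lambda\eta$ everywhere. Put $\bar f:=f\vee n^{-1}$ and $\bar f_0:=f_0\vee n^{-1}$. Every point strictly between the graphs of $\log\bar f$ and $\log\bar f_0$ lies in $K^+\setminus K^-$. Therefore
\[
H_{\R^3}(\bar f,\bar f_0)\leq\int(\bar f-\bar f_0)(\log\bar f-\log\bar f_0)\lesssim\Lambda\eta^2\log^3n.
\]
Both $f\wedge n^{-1}$ and $f_0\wedge n^{-1}$ have integral $\lesssim n^{-1}\log^3n$, so $H_{\R^3}(f,f_0)\lesssim\Lambda\eta^2\log^3n$ as well. Applying Theorem~\ref{thm:oracle} to $f/\int f$ and using~\eqref{eq:normalise}, we conclude that
\[
\E\,\dX^2\lesssim\bigl\{n^{-1}(\eta^{-1}\log n)^{3/2}+\Lambda\eta^2\bigr\}\log^3n\lesssim\Lambda^{3/7}n^{-4/7}\log^{27/7}n.\qedhere
\]
\end{proof}

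\section{Technical preparation}\label{sec:tech}

\subsection{Preliminary bounds for log-concave functions}

The first lemma gives a crude rate with control of all moments. Its reduction to convex level sets is the one used by \citet{CDSS} and \citet{KDR}. Here $\|Z\|_r:=(\E|Z|^r)^{1/r}$.

\begin{lemma}\label{lem:crude}
Let $\rho:=1/(d+3)$. For all $f_0\in\mathcal F_d$, $n\geq d+1$ and $r\geq1$,
\[
\Bigl\|\max_{i\leq n}\log\frac{\fn(X_i)}{f_0(X_i)}\Bigr\|_r\lesssim_r\log n,\qquad\|\dX^2\|_r\lesssim_rn^{-\rho}.
\]
\end{lemma}

\begin{proof}
Both variables are non-negative, so upper bounds suffice. Assume that $f_0$ is isotropic. Let $\phi:=\log\fn$, with maximum $M=\phi(x^*)$. Since $\{\phi(x)-M\}/2\leq\phi((x+x^*)/2)-M$, we have $\int e^{(\phi-M)/2}\leq2^de^{-M}$. Comparing the likelihood of $\fn$ with that of the density proportional to $e^{\phi/2}$ gives $\sum_i\{M-\phi(X_i)\}\leq2dn$. So some $d+1$ observations satisfy $\phi(X_i)\geq M-2d(d+1)$, and they span a simplex of volume at most $e^{2d(d+1)-M}$.

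The volume of $\conv\{X_1,\dots,X_{d+1}\}$ is $(d!)^{-1}\prod_{k=1}^d\dist(X_{k+1},\aff\{X_1,\dots,X_k\})$. By~\eqref{eq:iso}, each factor is at most $t$ with probability $\lesssim t$. A union bound gives $\Pr(M>t)\lesssim n^{d+1}e^{-t/d}$, so $\|M^+\|_r\lesssim_r\log n$. Also by~\eqref{eq:iso}, $f_0\lesssim1$ and $Pf_0^{-1/2}\lesssim1$. The first assertion follows, as does $\|\nu_n(\log f_0)\|_r\lesssim_rn^{1/2}$.

Let $\bar\phi:=\phi\vee(-\log n)$ and $D:=n^{-1}\sup_{K\text{ convex}}|\nu_n(K)|$. Integrating over the level sets of $\bar\phi$ gives
\[
\dX^2\leq(M^++\log n)D-n^{-1}\nu_n(\log f_0)+P(\bar\phi-\log f_0).
\]
We have $e^{\bar\phi}\leq(\fn+n^{-1/2}f_0)(1+n^{-1/2}/f_0)$. By Jensen's inequality and $\log(1+t)\leq t^{1/2}$, the last term is thus at most $n^{-1/2}+n^{-1/4}Pf_0^{-1/2}\lesssim n^{-1/4}$. By~\eqref{eq:grid} and~\eqref{eq:iso},
\[
\E D\lesssim n^{-1/2}\sum_QP(Q)^{1/2}+\tau\lesssim n^{-1/2}\tau^{-d/2}+\tau.
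\]
Take $\tau=n^{-1/(d+2)}$. The bounded differences inequality gives $\|D\|_{2r}\lesssim_rn^{-1/(d+2)}$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:local}
Let $V=-V$ be a convex body, let $g\colon3V\to[-\infty,\infty)$ be concave, and put $\delta^2:=|V|^{-1}\int_{3V}(e^{g/2}-1)^2$. If $\delta\leq c$, then $|g|\leq C\delta$ on $2V$.
\end{lemma}

\begin{proof}
Let $x\in2V$. For $v\in V$, at least one of $g(x\pm v)$ is at most $g(x)$, so $g\leq g(x)$ on at least half of $x+V$. If $g(x)<0$, this gives $(1-e^{g(x)/2})^2\leq2\delta^2$. Hence $g\geq-C\delta$ on $2V$. By concavity, $g\geq\{g(x)-C\delta\}/2$ on $(x+V)/2$, a set of volume $2^{-d}|V|$. This forces $g(x)\lesssim\delta$.
\end{proof}

\subsection{Geometry of the cells}

A \emph{generalised simplex} is an invertible affine image of $\{z\in[0,\infty)^d:z_1+\dots+z_r\leq1\}$ for some $0\leq r\leq d$.

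\begin{lemma}\label{lem:flags}
A line-free polyhedron $E$ is a union of at most $(d+1)\fl(E)$ generalised simplices with disjoint interiors. If $E$ has $k$ facets, then $k\leq\fl(E)$, and $\fl(E)\leq12k$ when $d\leq3$.
\end{lemma}

\begin{proof}
The closed cone generated by $E\times\{1\}$ is pointed, so it is the cone over a $d$-polytope $\bar E$ with at most $k+1$ facets. The non-empty faces of $E$ correspond to the faces of $\bar E$ not contained in the (possibly empty) face $G_\infty:=\bar E\cap\{x_{d+1}=0\}$. The barycentric subdivision of $\bar E$ has $\fl(\bar E)$ simplices, and the cone over each meets $\{x_{d+1}=1\}$ in a generalised simplex.

Say that a flag of $\bar E$ has type $r\in\{0,\dots,d\}$ if exactly $r$ of its members lie in $G_\infty$. If $r\geq1$, then $G_r\cap G_\infty=G_{r-1}$. Exactly one other face lies strictly between $G_{r-2}$ and $G_r$, where $G_{-1}:=\emptyset$. Substituting it for $G_{r-1}$ maps the flags of type $r$ injectively to those of type $r-1$. There are $\fl(E)$ flags of type $0$, so $\fl(\bar E)\leq(d+1)\fl(E)$.

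Every facet of $E$ belongs to a flag, so $k\leq\fl(E)\leq\fl(\bar E)$. If $d\leq2$, then $\fl(\bar E)\leq2(k+1)$. If $d=3$, each edge of $\bar E$ lies in four flags, and by Euler's formula there are at most $3(k+1)-6$ edges.
\end{proof}

For uniform densities, the first bound below is a form of the classical estimate for the wet part of a polytope \citep{BL,Schutt}.

\begin{lemma}\label{lem:wet}
Let $f=e^\ell\Ind_E$ with $E$ a polyhedron, $\ell$ affine and $q:=\int f<\infty$. Then
\[
\int_{\{\mu\leq s\}}f\lesssim\fl(E)\,s\log_+^{d-1}(q/s)\qquad\text{for all }s>0.
\]
If $d\geq5$, then also $\int\mu^{-4/d}f\lesssim\fl(E)^{4/d}q^{1-4/d}$.
\end{lemma}

\begin{proof}
The function $\mu$ is proportional to $f$ and unchanged by affine changes of variable, and it decreases when $E$ is replaced by a smaller polyhedron. By Lemma~\ref{lem:flags} and H\"older's inequality, it suffices to treat a generalised simplex with $q=1$. In that case the second bound follows by integrating the first.

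Choose the coordinates $z$ so that $f$ is maximal at the vertex $0$. Then $f\propto\exp(-\sum_j\alpha_jz_j)$ with all $\alpha_j\geq0$, and $\alpha_j>0$ for $j>r$. In the variables $x_j:=(\alpha_j+\Ind_{\{j\leq r\}})z_j$, for some $b\in[0,1]^d$ we have
\[
E=\{x\in[0,\infty)^d:x_0:=1-b^\top x\geq0\},\qquad f(x)\propto\exp\Bigl\{-\sum_{j=1}^d(1-b_j)x_j\Bigr\}.
\]
Since $E$ contains the standard simplex, $f\asymp e^{-(x_1+\dots+x_d)}$ on $E$.

Put $w_j:=v_j/(x_j\wedge1)$ and $c_j:=b_j(x_j\wedge1)/x_0$. The set $dU_x$ contains every $v$ with $\max_j|w_j|\leq1$ and $|\sum_jc_jw_j|\leq1$. If $c_k$ is the largest $c_j$, then this set of $w$ has volume $\gtrsim1/(1\vee c_k)$. Indeed, when $|w_j|\leq1/(2d)$ for all $j\neq k$, the admissible values of $w_k$ fill an interval of at least that length. Writing $\pi(t):=e^{-t}(t\wedge1)$, we deduce that $\mu\gtrsim\min_{0\leq k\leq d}\mu_k$, where
\[
\mu_0:=\prod_{j=1}^d\pi(x_j),\qquad\mu_k:=e^{-x_k}\frac{x_0}{b_k}\prod_{1\leq j\leq d,\ j\neq k}\pi(x_j),
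\]
and $\mu_k:=\infty$ if $b_k=0$.

Under $e^{-t}\,dt$ on $[0,\infty)$, both $\{\pi(t)\leq u\}$ and $\{t\leq t_0:e^{-t}(t_0-t)\leq u\}$ have measure $\lesssim u$, uniformly in $t_0$. To see this, split the first set at $t=1$ and the second at $t=t_0-1$. With the other coordinates fixed, $x_0/b_k$ has the form $t_0-x_k$. Integrating first over $x_k$ and then over the other coordinates therefore gives
\[
\int_{\{\mu_k\leq s\}}f\lesssim\Pr(\xi_1\cdots\xi_d\leq Cs)\lesssim s\log_+^{d-1}(1/s),
\]
where the $\xi_j$ are independent and uniform on $[0,1]$. The same argument applies to $\mu_0$.
\end{proof}

\begin{lemma}\label{lem:barrier}
In the setting of Lemma~\ref{lem:wet}, with $d\geq2$, there is a convex function $\beta$ on $\Int E$ such that $\beta\asymp\mu^{-2/d}$ and $(\det D^2\beta)^{1/d}\gtrsim f^{2/d}\mu^{-4/d}$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\alpha:=\nabla\ell$ and $M_x:=(E-x)\cap(x-E)$. For a subspace $V$ of dimension $k\geq1$, let $h_x\geq0$ be the support function of $(E-x)\cap V$, let $K_x$ be the polar of this set in $V$, and put
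\[
\varphi_V(x):=\int_Ve^{-h_x(\vartheta)}\,d\vartheta=k!\,|K_x|,\qquad\psi:=\log\varphi_V.
\]
Volumes of subsets of $V$ are $k$-dimensional. The polar of $M_x\cap V$ is $\conv(K_x\cup-K_x)$. So the Rogers--Shephard inequality $|K_x-K_x|\leq4^k|K_x|$ and John's theorem give $\varphi_V(x)\asymp1/|M_x\cap V|$.

Each $h_x(\vartheta)$ is concave in $x$. Since $\varphi_V^{-1/k}$ is a multiple of the power mean of order $-k$ of $h_x$ over the unit sphere of $V$, it is concave too. Hence $\psi$ is convex, and $D^2\psi\succeq k^{-1}\nabla\psi\nabla\psi^\top$ almost everywhere. For $v\in V$ we have $h_{x+v}(\vartheta)=h_x(\vartheta)-\vartheta^\top v$. Thus the restriction of $D^2\psi$ to $V$ is the covariance matrix of the density $e^{-h_x}/\varphi_V(x)$. This density is bounded by $1/\varphi_V(x)$. Comparing its entropy with that of a Gaussian gives $\det(D^2\psi|_V)\gtrsim\varphi_V^2$.

The convex function $\beta_V:=e^{2(\psi-\ell)/d}$ satisfies
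\[
\frac{D^2\beta_V}{\beta_V}=\frac2dD^2\psi+\frac4{d^2}(\nabla\psi-\alpha)(\nabla\psi-\alpha)^\top\succeq c\,(D^2\psi+\alpha\alpha^\top).
\]
If $V=\alpha^\perp$, then $\det(D^2\psi+\alpha\alpha^\top)\geq\|\alpha\|^2\det(D^2\psi|_V)$. Let $\varphi_0:=\varphi_{\R^d}$ and $\varphi_1:=\|\alpha\|\varphi_{\alpha^\perp}$, with $\varphi_1:=0$ if $\alpha=0$. The convex functions $\beta_i:=(\varphi_i/f)^{2/d}$ then satisfy
\[
(\det D^2\beta_i)^{1/d}\gtrsim\beta_i\varphi_i^{2/d}=f^{2/d}\beta_i^2,\qquad i=0,1.
\]
Finally, suppose that $\alpha\neq0$ and let $w:=\max_{v\in M_x}\alpha^\top v$. The volume of a symmetric convex body is comparable to its width in any direction times the volume of the orthogonal central section. So $|M_x|\asymp w|M_x\cap\alpha^\perp|/\|\alpha\|$ and $|U_x|\asymp(w\wedge1)|M_x\cap\alpha^\perp|/\|\alpha\|$. Hence $1/|U_x|\asymp\varphi_0+\varphi_1$, which is also true when $\alpha=0$. We may take $\beta:=\beta_0+\beta_1$.
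\end{proof}

\subsection{Empirical processes indexed by convex functions}

For a convex $1$-Lipschitz function $u$ on $\R^d$, the Moreau envelope is $\tilde u(y):=\min_x\{u(x)+\|x-y\|^2/2\}$. Let $p_u(y)$ be the minimiser. It is standard that $p_u$ and $\nabla\tilde u=\mathrm{id}-p_u$ are $1$-Lipschitz, that $\|\nabla\tilde u\|\leq1$, and that $u-1/2\leq\tilde u\leq u$. Moreover $p_u$ is onto, since $p_u(x+\xi)=x$ for any subgradient $\xi$ of $u$ at $x$. The next lemma is in the spirit of the use of parallel bodies by \citet{Dudley} and \citet{Bronshtein}.

\begin{lemma}\label{lem:moreau}
If $u,v$ are convex and $1$-Lipschitz on $\R^d$, then $\int_\B(u-v)^2\leq\int_{2\B}(\tilde u-\tilde v)^2$.
\end{lemma}

\begin{proof}
Using $p_u(y)$ as a competitor in the definition of $\tilde v(y)$ gives $\tilde u(y)-\tilde v(y)\geq(u-v)(p_u(y))$. Hence, for $t>0$,
\[
\{x\in\B:u(x)-v(x)>t\}\subseteq p_u\bigl(\{y\in2\B:\tilde u(y)-\tilde v(y)>t\}\bigr).
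\]
A $1$-Lipschitz map does not increase volume. Add the resulting inequality to the one with $u$ and $v$ exchanged, and integrate against $2t\,dt$.
\end{proof}

We need two facts about the functionals $\gamma_1,\gamma_2$ of \citet[Theorems~2.2.23 and~2.4.1]{Talagrand}. Let $(Z_t)$ be a centred process on a finite set $T$ with metrics $d_1,d_2$. If
\[
\Pr(|Z_s-Z_t|\geq x)\leq2\exp\bigl(-\min\{x^2/d_2(s,t)^2,\,x/d_1(s,t)\}\bigr)\qquad\text{for all }x>0,
\]
then $\E\sup_{s,t}|Z_s-Z_t|\lesssim\gamma_1(T,d_1)+\gamma_2(T,d_2)$. If the process is Gaussian with canonical metric $d_2$, then $\gamma_2(T,d_2)\lesssim\E\sup_tZ_t$. Also, $\gamma_k$ is monotone in the metric and is at most a constant times the integral of the $(1/k)$th power of the metric entropy.

\begin{lemma}\label{lem:width}
Let $\mathcal C$ be the set of convex $1$-Lipschitz functions $u$ on $\R^d$ with $|u(0)|\leq1$. Let $N\geq1$, and suppose that $nP$ has density $\lesssim N$ on a Borel set $A\subseteq\B$. Then $W:=\sup_{u\in\mathcal C}|\nu_n(u\Ind_A)|$ satisfies $\E W^2\lesssim N\omega_d(N)$.
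\end{lemma}

\begin{proof}
Replacing $X_i$ by $X_i'$ changes $W$ by at most $2\Ind_A(X_i)+2\Ind_A(X_i')$. So $\mathrm{Var}(W)\lesssim N$ by the Efron--Stein inequality, and it remains to bound $\E W$.

By \citet{Bronshtein}, the $t$-entropy of $\mathcal C$ in $L^\infty(\B)$ is $\lesssim t^{-d/2}$. Put $\tau:=N^{-2/d}$, and let $T\subseteq\mathcal C$ be a $\tau$-net in this norm with $0\in T$ and $\log\#T\lesssim N$. Replacing $\mathcal C$ by $T$ changes $\E W$ by $\lesssim N\tau\leq\{N\omega_d(N)\}^{1/2}$. By Bernstein's inequality and the first fact above,
\begin{equation}\label{eq:chaining}
\E\max_{u\in T}|\nu_n(u\Ind_A)|\lesssim\gamma_1\bigl(T,L^\infty(\B)\bigr)+N^{1/2}\gamma_2\bigl(T,L^2(\B)\bigr).
\end{equation}
The entropy bounds are $\gamma_1\lesssim\int_0^4(t\vee\tau)^{-d/2}\,dt$ and $\gamma_2\lesssim\int_0^4(t\vee\tau)^{-d/4}\,dt$. The first is $\lesssim\{N\omega_d(N)\}^{1/2}$ for every $d$. The second is $\lesssim\omega_d(N)^{1/2}$ unless $d=4$.

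Let $d=4$. Fix a smooth $\chi$ with compact support in $(-\pi,\pi)^4$ that equals $1$ on $2\B$, and let $G$ be the isonormal Gaussian process on $L^2([-\pi,\pi]^4)$. By Lemma~\ref{lem:moreau} and the second fact above,
\[
\gamma_2\bigl(T,L^2(\B)\bigr)\lesssim\E\max_{u\in T}G(\chi\tilde u).
\]
The functions $\chi\tilde u$ and their weak derivatives up to order two are uniformly bounded. So their coefficients $c_k$, $k\in\mathbb Z^4$, in the real Fourier basis satisfy $\sum_k(1+\|k\|)^4c_k^2\lesssim1$. By the Cauchy--Schwarz inequality, the frequencies $\|k\|\leq N^{1/4}$ contribute
\[
\lesssim\Bigl\{\sum_{\|k\|\leq N^{1/4}}(1+\|k\|)^{-4}\Bigr\}^{1/2}\lesssim\log^{1/2}(eN)
\]
to the expected maximum. The remaining part of each $\chi\tilde u$ has $L^2$ norm $\lesssim N^{-1/2}$, so these parts contribute $\lesssim N^{-1/2}(\log\#T)^{1/2}\lesssim1$. Substituting in~\eqref{eq:chaining} completes the proof.
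\end{proof}

The last lemma is the matching lower bound. Recall the class $\mathcal V$ defined before Proposition~\ref{prop:perturb}.

\begin{lemma}\label{lem:bumps}
Let $N\geq1$, and suppose that $nP$ has density between $N/2$ and $2N$ on $[1,2]^d$. Then there is a data-dependent $v\in\mathcal V$ with $\E\,\nu_n(v)\gtrsim\{N\omega_d(N)\}^{1/2}$.
\end{lemma}

\begin{proof}
Fix a smooth $w$ with compact support in $(0,1)^d$, $\int w=0$ and $\int w^2=1$. Let $L:=\lfloor d^{-1}\log_2N\rfloor$. For a dyadic cube $Q=x_Q+2^{-l}[0,1)^d\subseteq[1,2)^d$ of level $l=l(Q)\in\{0,\dots,L\}$, put
\[
w_Q(x):=w\bigl(2^l(x-x_Q)\bigr),\qquad Z_Q:=\nu_n(w_Q)/(N|Q|)^{1/2}.
\]
We have $\mathrm{Var}\,\nu_n(w_Q)\geq(N/2)\inf_a\int_Q(w_Q-a)^2=N|Q|/2$, so $\E Z_Q^2\geq1/2$. Since $N|Q|\geq1$, \eqref{eq:fourth} gives $\E Z_Q^4\lesssim1$. Consequently $\E|Z_Q|\gtrsim1$.

For a fixed level $l$, the function $v:=c\,4^{-l}\sum_{Q:\,l(Q)=l}\mathrm{sgn}(Z_Q)w_Q$ belongs to $\mathcal V$ and has $\E\,\nu_n(v)\gtrsim N^{1/2}2^{l(d-4)/2}$. This proves the lemma for $d\leq3$ on taking $l=0$, and for $d\geq5$ on taking $l=L$.

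For $d=4$ we use all levels. Let $Q_k(x)$ be the cube of level $k$ containing $x$, and put
\[
S_l(x):=\sum_{k=0}^l4^{-k}Z_{Q_k(x)}D^2w_{Q_k(x)}(x),\qquad S^*(x):=\max_{l\leq L}\|S_l(x)\|+\max_{l\leq L}|Z_{Q_l(x)}|.
\]
Fix $x$ and write $Q_k=Q_k(x)$ and $S_{-1}=0$. For $l<l'$, each entry of $S_{l'}(x)-S_l(x)$ is $\nu_n(h)$ for some $h=\sum_{l<k\leq l'}t_k(N|Q_k|)^{-1/2}w_{Q_k}$ with deterministic $|t_k|\lesssim1$. At a point for which $Q_k$ is the smallest of these cubes containing it, $|h|\lesssim(N|Q_k|)^{-1/2}$. Hence $|h|\lesssim1$ and $nPh^2\lesssim l'-l$. By~\eqref{eq:fourth}, $\E\|S_{l'}(x)-S_l(x)\|^4\lesssim(l'-l)^2$. Every partial sum splits into increments over dyadic intervals of levels, with at most one of each length. Therefore
\[
\{\E S^*(x)^4\}^{1/4}\lesssim\sum_{r\geq0:\,2^r\leq L+1}\Bigl(\frac{L+1}{2^r}\,2^{2r}\Bigr)^{1/4}\lesssim(L+1)^{1/2}.
\]

Call $Q$ \emph{good} if it contains the centre $x$ of a cube of level $L$ with $S^*(x)\leq K(L+1)^{1/2}$. By Markov's inequality, $Q$ fails to be good with probability $\lesssim K^{-4}$. For a large enough constant $K$, the Cauchy--Schwarz inequality gives $\E(Z_Q^2\Ind_{\{Q\text{ good}\}})\geq1/4$. Put
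\[
u:=\sum_{Q\text{ good}}4^{-l(Q)}Z_Qw_Q.
\]
Since $4^{-l(Q)}=|Q|^{1/2}$ in dimension four,
\[
\E\,\nu_n(u)=N^{1/2}\sum_Q|Q|\,\E\bigl(Z_Q^2\Ind_{\{Q\text{ good}\}}\bigr)\geq N^{1/2}(L+1)/4.
\]

It remains to bound $D^2u(y)$, which vanishes if $y$ lies in no good cube. Otherwise, because ancestors of good cubes are good, the good cubes containing $y$ are $Q_0(y),\dots,Q_l(y)$ for some $l$, and $D^2u(y)=S_l(y)$. Let $x\in Q_l(y)$ be a point witnessing that this cube is good. As $D^2w$ is Lipschitz,
\[
\|S_l(y)\|\leq\|S_l(x)\|+C\sum_{k=0}^l2^{k-l}|Z_{Q_k(x)}|\lesssim(L+1)^{1/2}.
\]
Thus $v:=c(L+1)^{-1/2}u$ belongs to $\mathcal V$, and $\E\,\nu_n(v)\gtrsim\{N\log(eN)\}^{1/2}$.
\end{proof}

\end{document}
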